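\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{df}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\De}{\operatorname{De}}

\title[Complete Interpolating Sequences for Polytopes]{On Complete Interpolating Sequences for Polytopes Equidecomposable with a Cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
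It is shown that $L_2(S)$ has a Riesz basis of exponentials with real frequencies whenever the polytope $S\subset\R^d$ can be cut into finitely many polytopes and reassembled by translations into a cube. The dimension is arbitrary, $S$ need not be convex or connected, and no condition is placed on the translations or on the directions of the cuts. The Paley--Wiener space of such a polytope therefore has a complete interpolating sequence, and is a quasi shift-invariant space with a Riesz basis of translates.
\end{abstract}

\maketitle

\section{Introduction}

A function whose spectrum lies in an interval is determined, stably and without redundancy, by its values on an arithmetic progression. Much of nonuniform sampling theory rests on the point sets that share this property, the complete interpolating sequences. In several variables the spectrum $S$ can have many shapes, and it is no longer clear that even one such sequence exists. To find one is to find a Riesz basis of exponentials for $L_2(S)$.

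This question limits the theory of the quasi shift-invariant spaces
\[
V(\psi,\X):=\overline{\operatorname{span}}\{\psi(\cdot-\lambda):\lambda\in\X\}.
\]
Hamm and Ledford \cite{HL} obtained structure, interpolation and recovery theorems for these spaces when $\X$ is a complete interpolating sequence for an interval. They identified the shortage of exponential Riesz bases as the main obstacle to a multivariate theory. We consider the following problems.

\begin{problem}\label{P1}
For which polytopes $S\subset\R^d$ does $L_2(S)$ have a Riesz basis of exponentials?
\end{problem}

\begin{problem}\label{P2}
Is it enough that $S$ can be cut into polytopes and reassembled by translations into a cube?
\end{problem}

Lyubarskii and Rashkovskii \cite{LR} constructed bases for symmetric convex lattice polygons. Grepstad and Lev \cite{GL1} and Kolountzakis \cite{Kol} treated sets that multi-tile with a lattice. Kozma and Nitzan \cite{KN1,KN2} treated finite unions of axis-parallel boxes, and Debernardi and Lev \cite{DL} treated symmetric convex polytopes all of whose faces are symmetric. The result closest to Problem \ref{P2} is that of Grepstad and Lev \cite{GL2}, in which the translations come from a suitable group of rank $d+1$. In the negative direction, Kozma, Nitzan and Olevskii \cite{KNO} found a set with no basis. Wan \cite{Wan} and Ortega-Cerd\`a \cite{OC} recently showed that balls and triangles have none, and Wan's theorem covers every convex polytope with a facet parallel to no other. Lev and Liu \cite{LL} proved that the condition in Problem \ref{P2} is necessary for an \emph{orthogonal} basis.

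We show that \emph{the answer to Problem \ref{P2} is yes in every dimension} (Theorem \ref{main}). There are two difficulties. The translations may have arbitrary arithmetic, so that no single lattice is adapted to $S$. Moreover, the dissection may need cuts parallel to no facet of $S$. Cuts parallel to the facets preserve additional invariants of Dehn type (Example \ref{dehn}), and we remove these by a $K$-theoretic argument.

The folding argument used below is that of \cite{KN1,KN2}, with generic shifts as in \cite{Kol}. We also borrow the limits of shrinking point clusters from \cite{dBR}, logarithms of difference operators from McMullen's polytope algebra \cite{McM2}, and asymptotic morphisms from \cite{CH}. The rounding of bounded cochains is in the spirit of \cite{BW}. Deletion and restriction of hyperplanes, the line bundle of a polytope in toric geometry, and linearization by Schur complements are standard devices.

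Section \ref{prelim} collects preliminaries. Section \ref{game} shows that a polytope with vanishing invariants can be cancelled with the help of boundedly many small pieces (Theorem \ref{empty}), and Section \ref{bounded} disposes of those pieces (Theorem \ref{small}). Section \ref{points} converts such cancellations into point samples. The main theorem is proved in Section \ref{exist}, and examples and remarks follow.

\section{Preliminaries}\label{prelim}

Sets and functions that agree almost everywhere are identified, and $e(t):=e^{2\pi it}$. For bounded $S\subset\R^d$, the space $PW_S$ consists of the functions $\check F(l)=\int F(x)e(l\cdot x)\,dx$ with $F\in L_2(S)$. We write $P_S$ for the orthogonal projection of $L_2(\R^d)$ onto it.

\begin{df}
A set $\X\subset\R^d$ is a \emph{complete interpolating sequence} (CIS) for $PW_S$ if $f\mapsto f|_\X$ is an isomorphism of $PW_S$ onto $\ell_2(\X)$.
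\end{df}

By duality, this says that $(e(\lambda\cdot x))_{\lambda\in\X}$ is a Riesz basis for $L_2(S)$. The existence of a CIS is unaffected by invertible affine maps of $S$.

\subsection{Polytopes and Hadwiger Invariants}

A \emph{polytope} is a finite union of simplices of full dimension. Let $U$ be a finite set of pairwise nonparallel vectors spanning $\R^k$. A \emph{convex $U$-polytope} is one whose facets are orthogonal to members of $U$, and a \emph{$U$-function} is an integer combination of their indicators. A finite sum of terms $g-g(\cdot-t)$, with $g$ a polytopal function of this kind, is called \emph{trivial}.

Fix $n\in U$, put $v=n/|n|^2$, and call $s=n\cdot x$ the \emph{height} of $x$. The \emph{traces} of a $U$-function $\mu$ are
\[
\mu_{s\pm}(y):=\lim_{t\to s\pm}\mu(y+tv),\qquad y\in n^\perp.
\]
They are $U|n$-functions, where $U|n$ is the projection of $U$ to $n^\perp$ with zeros and parallel repetitions discarded. We say that $\mu$ has an \emph{$n$-facet} at height $s$ if $\mu_{s+}\ne\mu_{s-}$, and we put
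\[
J_n\mu:=\sum_s(\mu_{s+}-\mu_{s-}).
\]
Suppose $U\setminus\{n\}$ spans. Then every convex $U|n$-polytope is the only $n$-facet of a convex $U$-polytope of comparable diameter, lying on whichever side we choose. To see this, extend its inequalities and intersect with a half-space and a parallelepiped. We call this polytope a \emph{cap}.

The \emph{Hadwiger invariants} of $\mu$ are $\int\mu$ and the integrals of the iterated jumps $J_{n'}\cdots J_n\mu$ over subspaces of positive dimension. The latter are the \emph{lower} invariants. We write $\HH(\mu)$ for the list of all of them, and call $\mu$ \emph{balanced} if $\HH(\mu)=0$.

The invariants are additive and translation invariant. They are homogeneous of degrees $1,\dots,k$, and $x\mapsto-x$ changes only their signs. The lower invariants of a parallelepiped vanish. For a convex polytope with prescribed normals, each invariant is an alternating sum of volumes of faces. It is therefore a continuous piecewise polynomial function of the constants in the defining inequalities, and vanishes when the polytope degenerates (see \cite{McM1}).

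\begin{theorem}[\cite{JT,Sah}]\label{JTS}
A polytopal function is balanced if and only if it is trivial, with cuts allowed in all directions. A polytope is equidecomposable with a cube by translations if and only if its lower invariants vanish.
\end{theorem}

Let $\kappa$ be a compactly supported piecewise polynomial with jumps $J_y$ at the points $y\in Y$, and let $\beta(t)=\{t\}-\frac12$. The Euler--Maclaurin formula gives, uniformly in $s$,
\begin{equation}\label{EM}
\sum_{j\in\Z}\kappa(s+jH)=\frac1H\int\kappa+\sum_{y\in Y}J_y\,\beta\Big(\frac{y-s}H\Big)+O(H).
\end{equation}
We apply this to the coordinates of $\kappa(s)=\HH(\mu_s)$, whose jumps are $\HH(\mu_{s+}-\mu_{s-})$. If $\mu$ is balanced, the jumps sum to zero. Also $\int\kappa=0$ by Theorem \ref{JTS}, since this integral is additive and translation invariant in $\mu$.

\begin{lemma}\label{correct}
There is $C=C(U)$ such that for each $\delta>0$ there is $\delta'>0$ with the following property. Every vector of norm less than $\delta'$ in the real span of the $\HH(\mu)$ is the invariant vector of a signed sum of at most $C$ convex $U$-polytopes of diameter at most $\delta$.
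\end{lemma}

\begin{proof}
Write $\HH(\lambda P)=\sum_{j=1}^k\lambda^j\HH_j(P)$, and fix small distinct $\lambda_1^0,\dots,\lambda_k^0>0$. By Vandermonde's determinant, $\sum_i(\HH(\lambda_iP)-\HH(\lambda_i^0P))$ covers a neighborhood of $0$ in the span of the $\HH_j(P)$ as $\lambda$ varies near $\lambda^0$. Now add over finitely many $P$ for which these vectors span.
\end{proof}

\subsection{Folding}

Let $L$ be a lattice, $L^*$ its dual, and $\T=\R^d/L$. The \emph{levels} of $S$ are the nested sets
\[
E_j:=\{x\in\T:m(x)\ge j\},\qquad m:=\sum_{\omega\in L}\one_S(\cdot+\omega).
\]
View $F\in L_2(S)$ as assigning to each $x$ a vector with $m(x)$ entries. Let $\ell_1,\ell_2,\dots$ be uniformly bounded linear forms on these vectors. Suppose the determinant of the first $m(x)$ of them is bounded away from zero. Then $F\mapsto(f_j):=(\one_{E_j}\ell_jF)$ is an isomorphism onto $\bigoplus L_2(E_j)$, and
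\begin{equation}\label{tri}
\ell_jF=f_j+\sum_{i<j}T_{ji}f_i
\end{equation}
for bounded functions $T_{ji}$. Indeed, off $E_j$ the form $\ell_j$ is a combination of $\ell_1,\dots,\ell_{m(x)}$. If each $E_j$ has a CIS $\Lambda_j\subset L^*$, then by triangularity the Fourier coefficients of the $\ell_jF$ on the $\Lambda_j$ define an isomorphism.

A \emph{box set} is a finite union of axis-parallel boxes, or its image in $\T$.

\begin{lemma}\label{KN}
If $L\subset\Q^d$, every box set in $\T$ has a CIS in $L^*$.
\end{lemma}

\begin{proof}
For $L=q^{-1}\Z^d$ this is the theorem of Kozma and Nitzan \cite[Theorem 2]{KN2}. Any rational $L$ is reached from such a lattice by steps $L'\supset L$ with cyclic quotient. For one step, fold by $L'$ and take
\[
\ell_jF(x)=\sum_{\omega\in L'/L}e(ja\cdot(x+\omega))F(x+\omega),
\]
where $a\in L^*$ is a faithful character of $L'/L$. The determinants are of Vandermonde type, and the levels are box sets.
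\end{proof}

\section{A Cancellation Game}\label{game}

\subsection{Positions and Moves}

A \emph{position} in $\R^k$ is a finite list of nonnegative $U$-functions, called \emph{channels}, each with a sign. Its \emph{total} is their signed sum. Any channel may be translated at will. A \emph{move} with vector $t$ replaces a positive channel $f$ and a negative channel $g$ by
\[
(f-g(\cdot+t))_+\quad\text{and}\quad(g-f(\cdot-t))_+.
\]
For sets $A$ and $B$, this removes the overlap of $A+t$ and $B$ from both. Moves only decrease channels, create no new directions of facets, and change the total by a trivial function. An \emph{insertion} adds a convex $U$-polytope as a new channel of either sign.

The \emph{rank} of a position is the least dimension of a $\Q$-subspace of $\R^k$ that meets every hyperplane carrying a facet of a channel. The \emph{cost} of a play is the number of insertions plus the dimension of the $\Q$-span of the translations used and of the inserted vertices. A play raises the rank by at most its cost. The rank of a trace is bounded in terms of the rank and $U$. In this section, \emph{bounded} means bounded in terms of $U$ and the initial rank.

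We use four devices.

\emph{Sweeps.} Let $\Gamma$ be a discrete group. Make all moves with $t\in\Gamma$ between all pairs in some collection of channels; only finitely many have any effect. Afterwards no $\Gamma$-orbit meets channels of both signs. The $\Gamma$-periodized sums of the positive and of the negative channels are thus the positive and negative parts of the periodized total, which is unchanged.

\emph{Traces.} A move with $t\perp n$ acts as a move on the traces at a given height and side. An insertion there is realized by inserting a cap on that side.

\emph{Stacks.} Suppose some channels are supported at heights within $H/10$ of $H\Z$. Their \emph{stacks} are their $\Z Hv$-periodizations, restricted to the \emph{window} $|s|\le H/10$. A move between stacks with $|n\cdot t|\le H/5$ is realized by the moves $t+jHv$, $j\in\Z$, since these pair only points lying over corresponding points of the stacks. A polytope inserted in the window is its own stack. Hence every play on the stacks that stays in the window can be realized, and stacking can be iterated.

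\emph{Dirichlet periods.} Let $Y$ be a finite set of heights, generating a group with basis $b_1>0,b_2,\dots,b_r$. Given $\eps>0$, Dirichlet's theorem gives arbitrarily small $H\in b_1/\N$ such that $Y$ lies in the \emph{zone} $\operatorname{dist}(s,H\Z)\le\eps H$. We may also require that the remainders modulo $H$ of the points of $Y$ be integer combinations of the remainders $b_2',\dots,b_r'$. The numbers $H,b_2',\dots,b_r'$ are independent over $\Q$. So if all $n$-facets have heights in $Y+H\Z$, stacking lowers $r$. When $r=0$ we take any small rational $H$.

\subsection{Emptying a Position}

\begin{lemma}\label{boxes}
If $U$ is a basis, a balanced position can be emptied at bounded cost, using insertions of arbitrarily small diameter.
\end{lemma}

\begin{proof}
Take $U$ to be the standard basis. Let $\De(\mu)\in\R\otimes_\Q\dots\otimes_\Q\R$ be Dehn's additive invariant, equal to $a_1\otimes\dots\otimes a_k$ on a box with sides $a_i$.

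We first show that a position with $\De(\mu)=0$ can be emptied without insertions. We use induction on $k$, the case $k=0$ being clear. Let $n=e_k$, let $Y$ be the set of heights of the $n$-facets, and take a Dirichlet period with $\eps=1/20$.

Outside the zone, the periodized sections $\sum_jf_{s+jH}$ do not depend on $s$. The Dehn invariant of their total is obtained from $\De(\mu)$ by extracting the coefficient of $H$ in the last factor, with respect to $H,b_2',\dots,b_r'$. So it is zero. By induction, these sections are emptied by moves $t+jHv$ with $t\perp n$. Such moves keep the $n$-facets at heights in $Y+H\Z$. We stack and repeat. When $r=0$ the channels have $n$-facets at one height at most, so they vanish. Each coordinate of each translation lies in the $\Q$-span of the corresponding coordinates of the facets, so the cost is bounded.

In general $\De(\mu)$ is a sum of boundedly many pure tensors with total volume zero. Subtract $a_1\cdots a_k\otimes1\otimes\dots\otimes1$ from each and telescope. This writes $\De(\mu)$ as a bounded sum of terms
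\[
a\otimes1\otimes\dots\otimes b\otimes c\otimes\cdots\;-\;ab\otimes1\otimes\dots\otimes1\otimes c\otimes\cdots.
\]
Such a term is unchanged if a rational number is added to $b$, so we may take $b$ tiny. After rational factors are moved between the slots, both tensors belong to signed boxes of tiny diameter. Inserting the negatives of these boxes makes $\De=0$.
\end{proof}

\begin{theorem}\label{empty}
For each $\delta>0$ there is $\delta'=\delta'(U,\delta)>0$ such that every position with $|\HH(\mu)|<\delta'$ can be emptied using insertions of diameter at most $\delta$. The cost is bounded in terms of $U$ and the rank, independently of $\delta$.
\end{theorem}

\begin{proof}
We use induction on $k$ and then on $\#U$. By Lemma \ref{correct} we may assume that the position is balanced. By Lemma \ref{boxes} we may assume that $U\setminus\{n\}$ contains a basis $U_0$, for some $n\in U$.

It suffices to remove all $n$-facets at bounded cost, using insertions of arbitrarily small diameter $\delta_1$. Indeed, the invariants are then those of the inserted pieces. They are small with $\delta_1$, and the induction hypothesis applies to $U\setminus\{n\}$.

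\emph{Step 1: combs.} Choose coordinates in which $U_0$ gives the coordinate hyperplanes and $s$ is a sum of coordinates, including $x_k$. For $H\ll\ell$ and $w=H/(100k)$, a \emph{comb} is a translate of
\[
X^{k-1}\times[0,w],\qquad X=\bigcup_{0\le j<\ell/H}[jH,jH+w].
\]
Modulo $H$, its heights fill an interval of length at most $H/100$. Its $H$-periodized section volume is at most $C\ell^{k-1}$. It is at least $c\ell^{k-1}$ on a subinterval of length $cH$, the \emph{core}. Here $c,C$ do not depend on $H$ or $\ell$.

A comb of either sign is made from $k$ inserted boxes of diameter $O(\ell)$. Start from a plate of thickness $w$. For each $a<k$, cut the slots across the $a$th axis with one box of the opposite sign, of width $H-w$ in that direction and length $2\ell$ in the others. Use a fresh layer of this box for each slot. What remains of these boxes has no $n$-facets, and is set aside until all $n$-facets are gone.

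\emph{Step 2: lowering the rank of the heights.} Consider a collection of channels with balanced total, whose $n$-facets have heights in $Y$. Fix a rational $\ell$ much smaller than $\delta_1$ and than the current window, if there is one. Take a Dirichlet period $H$. By \eqref{EM}, the periodized section volume of the total is $O(\eps+H)$ outside the zone. We make it negligible compared with $\ell^{k-1}$. Make two identical combs of opposite signs.

Sweep the collection by $\Gamma=\Z Hv+q^{-1}\Gamma_0$, where $\Gamma_0$ is a fixed lattice in $n^\perp$. As $q\to\infty$, normalized $\Gamma$-periodizations of a fixed $U$-function converge uniformly to its periodized section volume. So for large $q$, and outside the zone, the periodized sums of the positive and of the negative channels are both negligible compared with the periodization of a comb on its core.

Place the negative comb successively in $O(1)$ positions, avoiding the zone, so that its cores cover all heights at distance at least $H/20$ from $H\Z$. In each position, sweep it by $\Gamma$ against the positive channels. This empties them at those heights and uses only a small fraction of the core. Treat the negative channels in the same way with the positive comb.

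The combs have acquired no $n$-facets, and all other $n$-facets have heights in $Y+H\Z$. Place both combs at heights in $H\Z+[H/50,H/20]$, add them to the collection, and stack. The total is still balanced, the cost is bounded, and $r$ has dropped unless it was already zero.

\emph{Step 3: returning to a single hyperplane.} After boundedly many rounds of Step 2, the only height of an $n$-facet is $0$. Perform one more round. The invariants of the sections of the total are now continuous in $s$, so \eqref{EM} has no jump terms. This has two consequences after the round. The traces of the stacked total at $0\pm$ have invariants $O(H)$. Also, at every height the section volumes of all stacks together are $O(\ell^{k-1})$.

Insert two identical parallelepipeds of opposite signs, with $n$-facets at $s=\pm H/10$, diameter at most $\delta_1$, and section volume comparable to $\delta_1^{k-1}$. Sweep each of them against the stacks of the opposite sign, by a fine lattice in $n^\perp$. Since $\ell\ll\delta_1$, this empties all the stacks. One move between the two parallelepipeds then cancels their outer parts $|s|>H/20$, which were untouched.

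These two channels are their own stacks. We are therefore back in the original game, with all $n$-facets at height $0$, and with both traces of the total having invariants $O(H)$.

\emph{Step 4: the traces.} The traces have bounded rank, and $H$ is as small as we please. Apply the theorem in dimension $k-1$ to empty the traces at $0+$, inserting small caps above the hyperplane. Then do the same at $0-$, with caps below. The traces at $0+$ stay empty, so no $n$-facet remains.
\end{proof}

\section{Positions of Bounded Complexity}\label{bounded}

Let $U\subset\R^d$ contain the standard basis, and put $Q=[-1,1]^d$. The \emph{tools} are $Q$ and the sets $Q\cap\{\pm n\cdot x\ge0\}$, for $n\in U$ not parallel to an axis. Every sufficiently small convex $U$-polytope is an intersection of boundedly many translates of tools. The aim of this section is the following.

\begin{theorem}\label{small}
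For each $p$ there is $C=C(U,p)$ with the following property. Let $A_1,\dots,A_p,B_1,\dots,B_p\subset Q$ be unions of at most $p$ convex $U$-polytopes each, with $\sum\one_{A_j}-\sum\one_{B_j}$ balanced. Then there are at most $C$ tools $Y_i$ and a bounded matrix function $c$ on $\R^d$ such that multiplication by $c$, followed by orthogonal projection, is an isomorphism
\[
\bigoplus PW_{A_j}\oplus\bigoplus PW_{Y_i}\longrightarrow\bigoplus PW_{B_j}\oplus\bigoplus PW_{Y_i}.
\]
\end{theorem}

To obtain a uniform $C$, we treat all these configurations at once, as a family indexed by a set $I$.

Let $\F_U$ be the group of families of $U$-functions that are signed sums of uniformly many convex polytopes in a common ball. A family is \emph{trivial} if it is a finite sum of terms $g-g(\cdot-t)$, with $g\in\F_U$ and $t$ a bounded family of vectors.

Let $\mathcal C$ be the algebra of uniformly bounded, uniformly equicontinuous families of functions on $\R^d$, acting on $L_2(\R^d)$ by multiplication. Let $\A$ be the $C^*$-algebra spanned by the products of elements of $\mathcal C$ and projections $P_Y$ onto tools, with at least one projection in each product. Let $K_0(\A)$ be the Grothendieck group of projections in matrices over $\A$.

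Conjugation by $e(t\cdot l)\in\mathcal C$ translates spectra. Hence $\A$ contains the projections $P_E$ for each family of sets in $\F_U$, and the Fourier multipliers $\phi(D)$ for $\phi\in C_0(\R^d)$. The rule $\one_E\mapsto[P_E]$ defines a homomorphism
\[
\theta:\F_U\to K_0(\A)
\]
that vanishes on trivial families.

\subsection{Relations}

Put $D_0=(d+1)2^d$, and let $\mathbb F$ be the field generated by the coordinates of $U$. A \emph{relation} consists of the following data.
\begin{enumerate}[(i)]
\item A nonempty bounded polytope $\Delta=\{x:n_a\cdot x\le b_a\text{ for all }a\}$, with $\pm n_a\in U$ and with the $b_a$ linearly independent over $\mathbb F$.
\item Finitely many integers $\nu_j$ and bounded families of vectors $h_j=(h_{j,a})_a$, such that $\sum_j\nu_jg(h_j)=0$ at every index of $I$, for every polynomial $g$ of degree at most $D_0$.
\end{enumerate}
The polytope $\Delta$ is simple. Let $\Delta(h)$ be defined by the constants $b_a+h_a$, and put
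\[
r_q:=q\sum_j\nu_j\one_{\Delta(h_j/q)}.
\]
Near $h=0$ the invariants of $\Delta(h)$ are polynomials of degree at most $d$. So $r_q$ is balanced for large $q$.

\begin{lemma}\label{generate}
Let $\mathcal Z\subset\F_U$ be a group of balanced families that contains the trivial ones. Suppose that for each relation, $\mathcal Z$ contains $r_q$ for all multiples $q$ of some positive integer. Then $\mathcal Z$ contains every balanced family.
\end{lemma}

\begin{proof}
We use induction on the dimension $k$ and then on $\#U$, keeping $D_0$ and $\mathbb F$ fixed. Let $\mu$ be a balanced family.

Suppose that $U$ is a basis. Modulo trivial families, $\mu$ is a signed sum of boxes with sides $t_{i1},\dots,t_{ik}$, and $\sum_i\pm t_{i1}\cdots t_{ik}=0$. Let $\Delta$ be a box as in (i), and let $T_a(t)$ be the shift of the $a$th upper constant by $t$. Put
\[
G_a(t):=D_0!\sum_{s=1}^{D_0}\frac{(-1)^{s+1}}s\big(T_a(t/D_0!)-1\big)^s.
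\]
This has integer coefficients, and acts as $t\,\partial_a$ on polynomials of degree at most $D_0$. Hence $\sum_i\pm\prod_aG_a(t_{ia})$ defines a relation. Modulo trivial families a box is additive in each side, so only the terms $s=1$ contribute to $r_q$. It follows that $\mu-q^{k-1}r_q$ is trivial, and $\mu\in\mathcal Z$.

Otherwise, choose $n$ such that $U\setminus\{n\}$ spans. We claim that $J_n\mathcal Z\subset\F_{U|n}$ satisfies the hypotheses. It contains the trivial families, by the existence of caps. Given a relation in $n^\perp$, whose normals are projections of vectors $n_a\in\pm U$, consider
\[
\{n_a\cdot x\le b_a+b_0\,n_a\cdot v\text{ for all }a\}\cap\{n\cdot x\ge b_0\}\cap\Pi.
\]
Here $\Pi$ is a large parallelepiped with normals in $U\setminus\{n\}$, and $b_0$ and the constants of $\Pi$ are generic. Perturbing only the first group of constants gives a relation whose image under $J_n$ is the given one. This proves the claim.

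By induction, $J_n\mu=J_n\zeta$ for some $\zeta\in\mathcal Z$. Place signed caps on the $n$-facets of $\mu-\zeta$, and translate these caps along $v$ to height $0$. This changes $\mu-\zeta$ by a trivial family and removes all its $n$-facets. The result is a balanced member of $\F_{U\setminus\{n\}}$, and it lies in $\mathcal Z$ by induction on $\#U$.
\end{proof}

\subsection{Line Bundles}

Fix a relation. For each nonempty face $F$ of $\Delta$, including $\Delta$ itself, let $N_F$ be the span of the normals of the facets containing $F$. Choose $t_F(h)$, linear in $h$, such that $n_a\cdot t_F(h)=h_a$ for these facets. Let $\psi_F$ be the barycentric coordinate of the center of $F$ in the barycentric subdivision of $\Delta$. It vanishes on the facets not containing $F$.

Let $\B$ be the algebra of those $g\in C(\Delta)\otimes\mathcal C$ for which $g(x,\cdot)$ is invariant under translation along the normal of each facet containing $x$. For a bounded family $h$, the matrix
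\[
p_h(x,l):=\Big(\sqrt{\psi_F(x)\psi_{F'}(x)}\;e\big((t_{F'}(h)-t_F(h))\cdot l\big)\Big)_{F,F'}
\]
is a projection of rank one over $\B$. It defines a line bundle on the compact spectrum $\Omega$ of $\B$.

\begin{lemma}\label{torsion}
The class $\sum_j\nu_j[p_{h_j}]$ is torsion in $K_0(\B)$.
\end{lemma}

\begin{proof}
The Chern character is an isomorphism $K^0(\Omega)\otimes\Q\to\check H^{\rm ev}(\Omega;\Q)$; see \cite[Chapter V]{Kar}. So it suffices to prove that $\sum_j\nu_jc_1(p_{h_j})^r=0$ for all $r\ge0$. For $r=0$ this is part of (ii).

Choose linear surjections $\pi_F:\R^d\to\R^{\dim F}$ with kernel $N_F$. Cover $\Delta\times\R^d$ by the sets
\[
O_u=\{\psi_F>0\}\times\pi_F^{-1}\big(z+(-1,1)^{\dim F}\big),\qquad u=(F,z),\quad z\in\Z^{\dim F}.
\]
Multiplying $\psi_F$ by tent functions of $\pi_Fl$ gives a subordinate partition of unity in $\B$. The cover has multiplicity at most $D_0$. Sets that meet have nested faces, and each nonempty intersection is the product of an open star and a convex set. So the nerve is contractible. We use cochains on ordered tuples, and \emph{bounded} will mean bounded uniformly over $I$.

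Suppose $O_u$ and $O_{u'}$ meet and have faces $F\subset F'$. Then $t_{F'}-t_F\perp N_{F'}$, so the linear function $g_{uu'}(l)=(t_{F'}-t_F)\cdot l$ has bounded oscillation on the overlap. Let $\alpha_h(u,u')$ be its value at a point of the overlap chosen independently of $h$, and argue likewise if $F\supset F'$.

The cochain $\alpha_h$ is real-linear in $h$. It is unbounded, but its coboundary $\delta\alpha_h$ is bounded, because $g_{uu'}$ is a cocycle. Thus $z_h:=\delta\lfloor\alpha_h\rfloor$ is a bounded integer cocycle. It differs from $\delta\alpha_h$ by the coboundary of a bounded cochain.

For $1\le r\le D_0$, the values of the cup power $(\delta\alpha_h)^r$ are polynomials of degree $r$ in $h$. By (ii),
\begin{equation}\label{cob}
\sum_j\nu_jz_{h_j}^{\,r}=\delta w
\end{equation}
for a bounded real cochain $w$ of degree $2r-1$. Modulo $\Z$, the cochain $w$ is a cocycle. Since the nerve is contractible, $w\equiv\delta a$ modulo $\Z$ for some cochain $a$ with values in $[0,1)$. Replacing $w$ by $w-\delta a$, we may assume that it is bounded and integer valued.

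It remains to pass to a finite cover of $\Omega$. A set $O_u$ meets boundedly many sets whose faces are contained in its own. These are distinguished by their faces and by their indices $z$ modulo a large fixed integer. Color each pair (index in $I$, vertex $u$) by the face and residue of $u$, together with the values of the $z_{h_j}$ and the $w$ on the tuples, labelled by faces and residues, in which $u$ has the largest face. There are finitely many colors, and sets of the same color are disjoint. The value of each of our cochains on a tuple depends only on its colors.

Summing the partition of unity over each color gives finitely many elements of $\B$. They define a finite open cover of $\Omega$, and \eqref{cob} holds on its nerve. The transition functions of $p_h$ for this cover are the $e(g_{uu'})$. Their logarithms $g_{uu'}-\lfloor\alpha_h(u,u')\rfloor$ are continuous on the overlaps in $\Omega$, since they lie in $\B$ after multiplication by the two partition functions. So $z_h$ represents $c_1(p_h)$, up to a fixed sign. This settles $r\le D_0$. Higher powers vanish because the nerve has dimension less than $D_0$.
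\end{proof}

\begin{lemma}\label{twist}
We have $\theta(r_q)=0$ for all multiples $q$ of some positive integer.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the algebra of bounded sequences in $\A$, indexed by $q$, modulo null sequences. For $\phi\in C_0(\R^d)$ and $c\in\mathcal C$, the commutator of $\phi(D)$ and $c(\cdot/q)$ tends to zero in norm. This follows from Schur's test when $\phi$ is smooth and $c$ is Lipschitz, and by approximation in general. Therefore $\phi\otimes c\mapsto(\phi(D)c(\cdot/q))_q$ extends to a $*$-homomorphism
\[
\operatorname{Op}:C_0(\R^d)\otimes\mathcal C\to\mathcal Q.
\]
The element $\chi(g):=\operatorname{Op}(g)P_\Delta$ depends only on the restriction of $g$ to $\Delta$.

By a partition of unity, each $g\in\B$ is a limit of sums of terms $\phi\otimes g(x_0,\cdot)$, where $\Delta$ agrees with its tangent cone at $x_0$ on the support of $\phi$. The projection associated with this cone commutes with $g(x_0,\cdot/q)$, by the invariance in the definition of $\B$. So $\operatorname{Op}(g)$ commutes with $P_\Delta$, and $\chi:\B\to\mathcal Q$ is a $*$-homomorphism.

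Extend the $\psi_F$ continuously with compact support, and let $W$ be the column with entries
\[
W_F=\sqrt{\psi_F}(D)\,P_\Delta\,e(-t_F(h)\cdot l/q).
\]
Then $WW^*=\chi(p_h)$ in $\mathcal Q$. The operator $W^*W$ is the Fourier multiplier $\sum_F(\psi_F\one_\Delta)(x-t_F/q)$. The sets $\Delta+t_F/q$ and $\Delta(h/q)$ differ only near the facets not containing $F$, where $\psi_F$ is small. Hence this multiplier differs from $\one_{\Delta(h/q)}$ by a function tending uniformly to zero.

Thus $\chi(p_h)$ is equivalent to $(P_{\Delta(h/q)})_q$. An equivalence of projections in $\mathcal Q$ lifts to $\A$ for all large $q$. If $q_0$ is the order of the class in Lemma \ref{torsion}, then $q_0\sum_j\nu_j[P_{\Delta(h_j/q)}]=0$ for large $q$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
By Lemmas \ref{generate} and \ref{twist}, $\theta$ vanishes on balanced families. So $\bigoplus P_{A_j}$ and $\bigoplus P_{B_j}$ become equivalent after one projection is added to both.

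The projections associated with large cubes form an approximate unit for $\A$, since elements of $\mathcal C$ are uniform limits of bandlimited ones. Enlarging the added projection, we may therefore take it to be a sum of copies of $P_Q$. Approximate the equivalence by a matrix whose entries are finite sums of words
\[
c_0P_{Y_1}c_1\cdots P_{Y_r}c_r,
\]
closely enough that it remains an isomorphism between the two ranges.

For each word, acting on a component $f$, introduce new unknowns $u_i\in PW_{Y_i}$ and new outputs $u_i-P_{Y_i}c_iu_{i+1}$, where $u_{r+1}=f$. Replace the word by $c_0u_1$. The new block is unipotent, and its Schur complement is the previous operator. The enlarged operator is thus an isomorphism of the required form. The same tools serve for the whole family.
\end{proof}

\section{From Channels to Point Samples}\label{points}

Let $d\ge2$, let $L\subset\Q^d$, and let $E_j\subset\T$ be the levels of a polytope $S$. For $f\in L_2(\T)$, denote its Fourier coefficients by $\check f(l)$, $l\in L^*$. We first show that clusters of real points can imitate arbitrary real combinations of a few levels.

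\begin{proposition}\label{cluster}
Suppose that, in coordinates given by a basis of $L$, the set $S$ contains a cube of side $K^2+1$, where $K\ge2$. Select $K$ levels with indices $j_i>K^4$, and suppose that all other levels are box sets. Suppose there are uniformly bounded real matrices $C(l)$, $l\in L^*$, with $K$ columns, such that
\[
(f_i)_i\longmapsto\big(C(l)(\check f_i(l))_i\big)_{l\in L^*}
\]
maps $\bigoplus L_2(E_{j_i})$ isomorphically onto the $\ell_2$-sum of the target spaces. Then $PW_S$ has a CIS.
\end{proposition}

\begin{proof}
Each unselected level has a CIS $\Lambda_j\subset L^*$, by Lemma \ref{KN}. Change coordinates so that $L=\Z^d$. Put
\[
\alpha_i=(K(i-1),K(K-i)),\qquad 1\le i\le K,
\]
and let $\Sigma$ be the set of nonnegative pairs $\gamma$ that dominate no $\alpha_i$. Then $\#\Sigma\le K^4$. All derivatives below are in the first two variables.

Attach a functional to each level, as follows. To the first $\#\Sigma$ levels, which equal $\T$, attach $\partial^\gamma f(l)/\gamma!$ for $\gamma\in\Sigma$. To the level $j_i$ attach $\partial^{\alpha_i}f(l)/\alpha_i!$. To each remaining level attach $f(l+a_j)$.

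For $f=\check F$, these numbers are the Fourier coefficients of functions $\ell_jF$. After row operations and scalings, the determinant of the first $m(x)$ forms has rows $\omega^\gamma$, $\omega^{\alpha_i}$ and $e(a_j\cdot\omega)$, with $\omega$ ranging over $\Z^d\cap(S-x)$. This set contains a $K^2\times K^2$ grid, so the monomials are independent on it, and the exponentials span all functions on it. Only finitely many such sets occur. Hence \eqref{tri} holds for generic $a_j$.

In the variables $f_j'=\eps^jf_j$ we have $\eps^j\ell_jF=f_j'+O(\eps)$. For small $\eps$, we therefore obtain an isomorphism by taking the $j$th functional on $\Lambda_j$ for each unselected $j$, together with
\begin{equation}\label{rows}
\sum_{i=1}^KC_{ki}(l)\,\eps^{j_i}\,\partial^{\alpha_i}f(l)/\alpha_i!,\qquad l\in\Z^d,
\end{equation}
for each row $k$ of $C(l)$. Surjectivity shows that there are at most $K$ rows at each $l$. By a small perturbation, we may assume that only finitely many coefficient matrices occur in \eqref{rows}, and that their entries are nonzero.

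Fix one such matrix. For small $\tau$ put
\[
X_i(x)=\prod_{k=1}^K(x-k-\tau\xi_{ik}),\qquad Y_i(y)=\prod_{k=1}^K(y-k-\tau\zeta_{ik}),
\]
\[
G_i=X_1\cdots X_{i-1}Y_{i+1}\cdots Y_K.
\]
Here the real numbers $\xi_{ik}$ are nonzero and distinct, and so are the $\zeta_{ik}$. As $\tau\to0$,
\[
\frac{G_{i+1}(k,k)}{G_i(k,k)}\longrightarrow\frac{\xi_{ik}}{\zeta_{i+1,k}}.
\]
So we can make $(G_i(k,k))_i$ as close as we like to a nonzero multiple of the $k$th row.

List the roots of $X_1,X_2,\dots$ as $x_0,x_1,\dots$, and those of $Y_K,Y_{K-1},\dots$ as $y_0,y_1,\dots$. The nodes $(x_{\gamma_1},y_{\gamma_2})$, $\gamma\in\Sigma$, are unisolvent for the monomials with exponents in $\Sigma$, by Newton's formula. The interpolation remainder of the monomial with exponent $\alpha_i$ is $G_i$. Every other monomial outside $\Sigma$ has degree greater than $K(K-1)$.

Sample $f$ at $l+\eta(z,0,\dots,0)$, where $z$ runs over these nodes and over one point $(k,k)$ for each row. As $\eta\to0$, the normalized divided differences at the nodes tend to $\partial^\gamma f(l)/\gamma!$. The interpolation remainder at $(k,k)$, divided by $\eta^{K(K-1)}$, tends to
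\[
\sum_iG_i(k,k)\,\partial^{\alpha_i}f(l)/\alpha_i!.
\]
The symbols converge uniformly on $S$, so the convergence holds in the norm of operators from $PW_S$ to $\ell_2$. For fixed $\eta$, the samples and these quantities are related by finitely many invertible matrices. For small $\eta$, the clusters together with the sets $\Lambda_j+a_j$ thus form a CIS.
\end{proof}

Since the matrices $C(l)$ must be real, we play the game of Section \ref{game} on $\T$ with two sheets. A \emph{single channel} is a selected level, and is positive. A \emph{paired channel} consists of two sets $(A_+,A_-)$, its \emph{sheets}. A positive paired channel starts as $(E,E)$, and uses two selected levels equal to $E$. A negative one starts as $(\T,\T)$, and stands for two rows of $C(l)$ at every $l$. In both cases the sheets carry the functions $f_\pm=f_1\pm if_2$. The following operations are allowed.
\begin{enumerate}[(a)]
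\item A move between two paired channels, with vector $t$ on the $+$ sheets and $-t$ on the $-$ sheets.
\item The same with a single channel in the role of both positive sheets, provided that the two parts removed from it are disjoint.
\item Interchanging the sheets of a paired channel.
\item Emptying several paired channels at once, provided that some bounded matrix $c(l)$ has the following property. Multiplication of Fourier coefficients by $c$, followed by restriction, is an isomorphism from $L_2$ of the $+$ sheets of the positive members to $L_2$ of the $+$ sheets of the negative members, and $\bar c$ does the same for the $-$ sheets.
\end{enumerate}

\begin{lemma}\label{greedy}
If finitely many operations lead to a position consisting of box sets, then matrices $C(l)$ as in Proposition \ref{cluster} exist. They require two further selected levels equal to $\T$ for each negative channel.
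\end{lemma}

\begin{proof}
First empty each negative channel by a move against a positive channel $(\T,\T)$. The remaining positive channels can be sampled isomorphically by real rows. For a single channel this is Lemma \ref{KN}. For a paired channel, sample $f_1$ on a CIS for $A_+\cup A_-$ and $f_2$ on a CIS for $A_+\cap A_-$, and use \eqref{tri}. Call the resulting operator $T_\infty$.

Operation (c) is a real change of basis. Each other operation, say the $j$th, is associated with an operator $T_j$ given by bounded real matrices. In (a) it is rotation by the angle $2\pi t\cdot l$. In (b) it is the column $(\cos2\pi t\cdot l,\sin2\pi t\cdot l)$. In (d) it is the real form of $c$.

Decompose the domain as $\bigoplus\mathcal E_j\oplus\mathcal E_\infty$, and the space of the negative channels as $\bigoplus\mathcal D_j$, according to the time of removal. Among the blocks $\mathcal E_i\to\mathcal D_k$ of $T_j$ with $i,k\ge j$, only $\mathcal E_j\to\mathcal D_j$ is nonzero, and it is an isomorphism.

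Put $w_j=1-3^{-j}$ and $w_\infty=1$, and consider $(\sum_j\eps^{w_j}T_j,\ T_\infty)$. Rescale $\mathcal E_i$ by $\eps^{-w_i/2}$, $\mathcal D_k$ by $\eps^{-w_k/2}$, and the target of $T_\infty$ by $\eps^{1/2}$. If $\min(i,k)<j$, then $w_j>(w_i+w_k)/2$. So the rescaled operator tends in norm to a block diagonal isomorphism as $\eps\to0$.
\end{proof}

\section{Existence of Complete Interpolating Sequences}\label{exist}

Let $d\ge2$, and let $S$ be a polytope whose lower invariants vanish. Since $d|S|=\int_{\partial S}x\cdot\nu$, some hyperplane carries facets with nonzero total signed area. Choose coordinates in which this hyperplane is horizontal (that is, $x_d$ is constant on it) and each coordinate hyperplane is parallel to a facet. Let $U$ be the set of facet normals. A \emph{slab} is a subset of $\T$ given by an interval of values of $x_d$. A level is \emph{irregular} if it is not a union of slabs.

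\subsection{Choice of a Lattice}

\begin{lemma}\label{lattice}
There are $c,C>0$ such that, for arbitrarily large $N$, some lattice $L\subset\Q^d$, whose last coordinates form a group $H\Z$, has the following properties.
\begin{enumerate}[(i)]
\item In coordinates given by a basis of $L$, the set $S$ contains a cube of side $cN$.
\item At most $C\log^dN$ levels are irregular.
\item At least $cN$ levels equal one set $R$, which is a nonempty union of slabs of thickness at least $cH$, all contained in a slab of thickness $H/4$.
\item The sum $m_0$ of the irregular levels has no horizontal period outside $L$.
\item For each $n\in U$ not parallel to $e_d$, and each sign, some irregular level agrees near some point with a half-space of outer normal $\pm n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be the set of heights of the horizontal facets, and let $J_y$ be the jumps of the horizontal section volume of $S$. They sum to zero and are not all zero. Fix a small rational $\sigma\ne0$. Take a large integer $\nu$ such that every $\nu y$, $y\in Y$, is close to an integer. Put
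\[
H=(\nu+\sigma)^{-1},\qquad N=\lfloor\nu^{1/(d-1)}\rfloor.
\]
Then $y/H=\sigma y+o(1)$ modulo $1$. So $\phi(s)=\sum_yJ_y\beta((y-s)/H)$ is a nonconstant step function on $\R/H\Z$, with all its jumps in a short arc. Changing the sign of $\sigma$ reverses their order. We may therefore assume that $\phi$ does not attain its maximum outside this arc.

Let $L^*$ be generated by $e_d/H$ and by $b_i=(Nb_i',\beta_i/H)$ for $i<d$. Take the $b_i'$ uniformly random in small cubes around the standard basis of $\R^{d-1}$, and the $\beta_i$ uniformly random in $[0,1]$, all independently. Then (i) holds, and $L$ has density $M\asymp N^{d-1}/H$. By \eqref{EM}, the horizontal average of $m$ is
\[
\bar m(x_d)=M|S|+MH\phi(x_d)+O(1).
\]
Since $MH\asymp N^{d-1}$, both (ii) and (iii) will follow from
\begin{equation}\label{disc}
\|m-\bar m\|_\infty\le C\log^dN.
\end{equation}

Put $\eps=H/N^{d-1}$. Let $\varphi$ be a smooth probability density at scale $\eps$, supported in $\{|x|<\eps,\ x_d>0\}$. For each $x$, one of $\varphi(\pm\,\cdot)$ averages $m$ near $x$ without crossing a height in $Y+H\Z$. The error made in this averaging is at most the number of points of $x+L$ within $\eps$ of a non-horizontal facet.

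That number is at most the periodization of $g*\varphi$, where $g$ is a sum of boundedly many convex polytopes covering the $2\eps$-neighborhood of these facets, with horizontal sections of volume $O(\eps)$. The horizontal average of this periodization is $O(M\eps)=O(1)$. Poisson summation now gives
\begin{equation}\label{dual}
\|m-\bar m\|_\infty\le C+CM\sum_{\xi\in L^*\setminus\R e_d}\big(|\widehat{\one_S}|+|\widehat g|\big)(\xi)\,|\widehat\varphi(\xi)|.
\end{equation}

For $k\in\Z^{d-1}\setminus\{0\}$, the horizontal part of $\sum k_ib_i$ has size comparable to $N|k|$ and density at most $C(N|k|)^{1-d}$. Its vertical part is independent of this and uniform modulo $1/H$. So the points in \eqref{dual} have expected density at most $CM^{-1}$ everywhere.

By repeated use of the divergence theorem, the Fourier transform of a convex polytope is bounded by a constant times a sum, over its flags, of products $\prod_a(1+|\xi_a|)^{-1}$ in orthonormal coordinates adapted to the flag. The constant depends only on the diameter and the number of faces. Hence the right side of \eqref{dual} has mean $O(\log^dN)$. It is continuous in the parameters, so \eqref{disc} holds on a nonempty open set of them.

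Two further conditions are open and dense, by analyticity. The first is that $\widehat{\one_S}(b_i)\ne0$ for all $i<d$. This gives (iv), since $m-m_0$ depends only on $x_d$. The second is that no nonzero $\omega\in L$ with $|\omega|\le2\operatorname{diam}S$ carries the hyperplane of a non-horizontal facet to that of a facet. Then these facets do not cancel in $m$. Both orientations occur because the lower invariants vanish, so (v) follows. Finally, choose the parameters to be rational.
\end{proof}

\subsection{The Main Theorem}

\begin{theorem}\label{main}
Let $S\subset\R^d$ be a polytope that is equidecomposable with a cube by translations. Then $L_2(S)$ has a Riesz basis of exponentials with real frequencies. Equivalently, $PW_S$ has a complete interpolating sequence.
\end{theorem}

\begin{proof}
The case $d=1$ is the theorem of \cite{KN1}. Let $d\ge2$, and take $L$ from Lemma \ref{lattice} with $N$ large. The irregular levels are our single channels. We play to a position of box sets, using $O(\log^dN)$ selected levels in all. Lemma \ref{greedy} and Proposition \ref{cluster} then apply, because there are at least $cN$ levels equal to $R$, and at least $cN^d$ levels equal to $\T$. Channels consisting of box sets are set aside when no longer needed.

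\emph{Step 1: slabs.} Let $[a,b]$ be the smallest interval of heights containing $R$. Translate $S$ so that $a=-b$. A move of $(R,R)$ against a negative $(\T,\T)$, followed by a move of the result against a second $(R,R)$, produces
\[
\big(R\cap(R+te_d),\,R\cap(R-te_d)\big).
\]
For $t=2b-\lambda$ and $\lambda\le cH$, this is $(Z,-Z)$ for a slab $Z$ of thickness $\lambda$. Removing boundedly many such slabs from a negative $(\T,\T)$, and removing the result from a positive $(\T,\T)$ if need be, gives $(Z,-Z)$ for any slab $Z$, with either sign. Each slab costs $O(1)$ levels.

\emph{Step 2: a first box.} Call the case \emph{symmetric} if $m_0(z-x)=m_0(x)$ for some horizontal vector $z$. In that case, translate $S$ horizontally so that $z=0$; every irregular level is then symmetric. Call a paired channel \emph{pure} if it is $(X,-X)$ in the symmetric case, or $(X,\emptyset)$ otherwise. We identify a pure channel with $X$. Moves between pure channels of small diameter are exactly the moves of Section \ref{game}.

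Take a negative channel $(Z,-Z)$, where $Z$ is a thin slab centered on the horizontal torus through a point $z_0$. Consider a move (b) against an irregular level $E$, with $t=z_0-w$. It spares $z_0$ if $w$ is exterior to $E$. It removes a point $z$ of the $+$ sheet if $w+z-z_0$ is interior to $E$. It removes a point $z'$ of the $-$ sheet if $z'+z_0-w$ is interior to $E$.

Let $z\ne z_0$ lie on the central torus of $Z$. The functions $m_0$ and $m_0(\cdot+z-z_0)$ are distinct by (iv), and have equal integrals. Hence some level $E$ and an open set of $w$ remove a neighborhood of $z$ and spare a neighborhood of $z_0$. In the nonsymmetric case, the same holds for every $z'$ on the central torus of $-Z$.

By (v), another $2(d-1)$ moves remove a fixed neighborhood of $z_0$, except for the points whose horizontal coordinates differ from those of $z_0$ by less than a prescribed small amount. By compactness, finitely many moves of the first kind deal with the rest of the central tori. Choose the heights $\pm w_d$ of all these moves to be distinct, and then choose $Z$ thin enough. The moves then use disjoint parts of the original levels, so they are legal. The result is a pure negative box.

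\emph{Step 3: tools.} Such a box can erase all of a much thinner slab of the opposite sign except for a small cube. One uses a fresh horizontal layer of the box for each move. In the nonsymmetric case, after its sheets are interchanged, it can also erase the $-$ sheet of the slab. This gives pure positive cubes, and these in turn give pure negative cubes.

A move (b) of a small negative cube against a facet as in (v) leaves a half-cube. Removing that from a positive cube of the same size gives the complementary positive half-cube. So for any given $T$ we can make $T$ pure copies of each tool of Section \ref{bounded}, with each sign, all scaled by one small rational factor $\rho$. Each copy costs one or two slabs. We fix $T$, independently of $N$, in Step 6.

Any convex $U$-polytope of diameter at most $\delta=\rho/(10d)$ can be made, with either sign, by removing boundedly many tools from a cube. This is how insertions will be realized.

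\emph{Step 4: leaving the torus.} Empty each single channel by a move (b) with $t=0$ against a negative $(Z,-Z)$, where $Z=\{0<x_d<H/2\}$. Add slabs to the resulting collection of paired channels so that its $+$ sheets have signed volume zero.

Sweep the collection by $q^{-1}L/L$. For large $q$, what remains of the $+$ sheets has very small volume. A finer sweep against one cube of each sign then empties them. In the symmetric case the $-$ sheets are emptied at the same time. In the nonsymmetric case, repeat the procedure for the $-$ sheets, with two cubes whose sheets have been interchanged, and interchange them back afterwards.

Apart from box sets and unused tools, we are left with at most four pure channels inside a small cube. Call this position $\mathcal P$, and its total $\mu$.

Hadwiger invariants make sense on $\T$, because two polytopal functions with the same periodization differ by a trivial function. At the start, the total over all channels and sheets differed from $m$ by a combination of box sets, so its lower invariants vanished. Moves preserve this, and the tools come in opposite pairs. The signed volume of $\mathcal P$ is zero. Therefore $\HH(\mu)=0$ in the nonsymmetric case. In the symmetric case, $\HH(\mu)+\iota\HH(\mu)=0$, where $\iota$ is the linear involution induced by $x\mapsto-x$.

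\emph{Step 5: balancing in the symmetric case.} Here $\mathcal P$ has one channel of each sign, and operation (c) reflects a pure channel. Cut the cube containing $\mathcal P$ into a fine rational grid, ordered lexicographically, and put $u_z=\HH(\one_z\mu)$ for each cell $z$. These vectors tend to zero uniformly with the mesh.

Let $p$ be the number of invariants. The theorem of Hobby and Rice \cite{HR} says that any $p$ integrable functions on an interval are annihilated by a sign function with at most $p$ changes of sign. After rounding, we get signs $\epsilon_z$, with at most $p$ changes, for which
\[
u:=\tfrac12\sum_z\epsilon_z(u_z-\iota u_z)
\]
is as small as we please.

The cells with $\epsilon_z=-1$ form a union of $O(p)$ boxes. For each such box $\Pi$, make copies of $\Pi$ with both signs and move them against the two original channels of $\mathcal P$. They then have total $\one_\Pi\mu$. Reflect them and include them in $\mathcal P$. The new position has invariant vector $u$, and $\iota u=-u$. We arrange that $|u|<\delta'$, with $\delta'$ as in Theorem \ref{empty} and Lemma \ref{correct}.

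Finally, use the tools to make pieces with invariant vector $u/2$, by Lemma \ref{correct}. Reflect them, and keep them with the tools. Now $\mathcal P$ and the tools together are exactly balanced. In the nonsymmetric case this is already so. (The box sets left over from making the $\Pi$ are counted among the tools.)

\emph{Step 6: conclusion.} Each choice made in forming $\mathcal P$ was either subject only to open conditions, or required a point to lie on a facet, or was one of the two thicknesses needed to balance volumes in Step 4. So all choices can be made in the $\Q$-span of $\Q^d$, the vertices of $S$, and two further vectors. The rank of $\mathcal P$ is thus bounded independently of $N$ and $T$.

By Theorem \ref{empty}, $\mathcal P$ can be emptied with a number of insertions that is bounded independently of $N$ and $T$. We make the insertions from tools. Consider what remains of the tools used so far, together with their unused partners of the opposite sign. These form a balanced position, whose complexity $p'$ is bounded independently of $N$ and $T$.

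Apply Theorem \ref{small}, rescaled by $\rho$. It requires at most $C(U,p')$ further pairs of tools. We choose $T$ large enough for all these needs.

The spectra involved are small compared with $\T$. So after $c$ is replaced by a bandlimited smoothing, Poisson summation shows that multiplication by $c$ on $\R^d$ and on $L^*$ induce the same operator. On the $-$ sheets, the operator given by $\bar c$ is either the complex conjugate of this one or acts between zero spaces. Hence operation (d) empties these channels. The unused tools cancel in pairs, and only box sets remain.

We have used $O(\log^dN)$ single channels, slabs and full channels. This completes the proof.
\end{proof}

\begin{corollary}
Let $S$ be as in Theorem \ref{main}. There is a set $\X\subset\R^d$ with the following property. Whenever $\widehat\psi$ vanishes off $S$, and $|\widehat\psi|$ is bounded above and away from zero on $S$, the translates $(\psi(\cdot-\lambda))_{\lambda\in\X}$ are a Riesz basis for $V(\psi,\X)=PW_S$. Every element of this space is recovered stably from its samples on $\X$.
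\end{corollary}

\begin{proof}
Take $\X$ to be a CIS. The Fourier transforms of the translates are the image of a Riesz basis of exponentials under multiplication by $\widehat\psi$, which is an isomorphism of $L_2(S)$.
\end{proof}

\section{Examples}

\begin{example}
The hypothesis of Theorem \ref{main} is preserved by disjoint unions and by proper differences. So the theorem covers all finite unions of nonoverlapping parallelepipeds or zonotopes, in arbitrary orientations, and all polytopes obtained from these by removing others of the same kind. It also covers symmetric convex polytopes with symmetric facets, since each $J_n\one_S$ is then trivial. In particular it contains the existence results for polytopes in \cite{DL,GL1,KN2,LR}.
\end{example}

\begin{example}[Cuts in new directions]\label{dehn}
Let $T\subset\R^2$ be a triangle, and let $\lambda>0$ be irrational. Let $S\subset\R^4$ be a disjoint union of translates of the four sets
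\[
\pm(\lambda T\times T),\qquad\pm\big((-T)\times\lambda T\big).
\]
The invariants of odd codimension cancel by symmetry. Those of codimension two come from products of two edges, and cancel because $\lambda\cdot1-1\cdot\lambda=0$. So $L_2(S)$ has a Riesz basis of exponentials.

If the area of such a product is replaced by the tensor product of its sides, the same sum becomes a nonzero multiple of $\lambda\otimes1-1\otimes\lambda$ in $\R\otimes_\Q\R$. This quantity is preserved by translations and by cuts parallel to the facets of $S$. It vanishes on parallelepipeds with such facets. So cuts of this kind cannot turn $S$ into a union of parallelepipeds. It is Lemma \ref{torsion} that removes this obstruction.
\end{example}

\section{Remarks}

The pieces in Theorem \ref{main} cannot be allowed to be merely measurable. A disk is equidecomposable with a square by translations using measurable pieces \cite{GMP}, yet it has no Riesz basis of exponentials \cite{OC,Wan}.

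We have proved the sufficiency of the condition in Problem \ref{P2}. Its necessity, which would complete the answer to Problem \ref{P1}, is not treated here. The results of \cite{OC,Wan} show that it cannot simply be dropped.

The proof gives no useful estimate for the Riesz bounds, since it passes through many nested choices of small parameters. It would be of interest to know how the best bounds depend on the complexity of a dissection of $S$.

\begin{thebibliography}{99}

\bibitem{BW} J. Block and S. Weinberger, \emph{Aperiodic tilings, positive scalar curvature, and amenability of spaces}, J. Amer. Math. Soc. 5 (1992), 907--918.

\bibitem{dBR} C. de Boor and A. Ron, \emph{On multivariate polynomial interpolation}, Constr. Approx. 6 (1990), 287--302.

\bibitem{CH} A. Connes and N. Higson, \emph{D\'eformations, morphismes asymptotiques et $K$-th\'eorie bivariante}, C. R. Acad. Sci. Paris S\'er. I 311 (1990), 101--106.

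\bibitem{DL} A. Debernardi and N. Lev, \emph{Riesz bases of exponentials for convex polytopes with symmetric faces}, J. Eur. Math. Soc. 24 (2022), 3017--3029.

\bibitem{GMP} \L. Grabowski, A. M\'ath\'e and O. Pikhurko, \emph{Measurable circle squaring}, Ann. of Math. 185 (2017), 671--710.

\bibitem{GL1} S. Grepstad and N. Lev, \emph{Multi-tiling and Riesz bases}, Adv. Math. 252 (2014), 1--6.

\bibitem{GL2} S. Grepstad and N. Lev, \emph{Riesz bases, Meyer's quasicrystals, and bounded remainder sets}, Trans. Amer. Math. Soc. 370 (2018), 4273--4298.

\bibitem{HL} K. Hamm and J. Ledford, \emph{On the structure and interpolation properties of quasi shift-invariant spaces}, arXiv:1703.01533.

\bibitem{HR} C. R. Hobby and J. R. Rice, \emph{A moment problem in $L_1$ approximation}, Proc. Amer. Math. Soc. 16 (1965), 665--670.

\bibitem{JT} B. Jessen and A. Thorup, \emph{The algebra of polytopes in affine spaces}, Math. Scand. 43 (1978), 211--240.

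\bibitem{Kar} M. Karoubi, \emph{$K$-Theory: An Introduction}, Springer, 1978.

\bibitem{Kol} M. N. Kolountzakis, \emph{Multiple lattice tiles and Riesz bases of exponentials}, Proc. Amer. Math. Soc. 143 (2015), 741--747.

\bibitem{KN1} G. Kozma and S. Nitzan, \emph{Combining Riesz bases}, Invent. Math. 199 (2015), 267--285.

\bibitem{KN2} G. Kozma and S. Nitzan, \emph{Combining Riesz bases in $\R^d$}, Rev. Mat. Iberoam. 32 (2016), 1393--1406.

\bibitem{KNO} G. Kozma, S. Nitzan and A. Olevskii, \emph{A set with no Riesz basis of exponentials}, Rev. Mat. Iberoam. (2023), doi:10.4171/RMI/1411.

\bibitem{LL} N. Lev and B. Liu, \emph{Spectrality of polytopes and equidecomposability by translations}, arXiv:1902.00876.

\bibitem{LR} Yu. Lyubarskii and A. Rashkovskii, \emph{Complete interpolating sequences for Fourier transforms supported by convex symmetric polygons}, Ark. Mat. 38 (2000), 139--170.

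\bibitem{McM1} P. McMullen, \emph{Weakly continuous valuations on convex polytopes}, Arch. Math. 41 (1983), 555--564.

\bibitem{McM2} P. McMullen, \emph{The polytope algebra}, Adv. Math. 78 (1989), 76--130.

\bibitem{OC} J. Ortega-Cerd\`a, \emph{There are no Riesz bases of exponentials in balls and triangles}, arXiv:2609.18426.

\bibitem{Sah} C.-H. Sah, \emph{Hilbert's Third Problem: Scissors Congruence}, Pitman, 1979.

\bibitem{Wan} Z. Wan, \emph{Sets with no Riesz bases of exponentials}, arXiv:2609.16674.

\end{thebibliography}

\end{document}
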